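\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\G}{\mathbf{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\tr}{\operatorname{tr}}

\title{On the minimal diameter of congruence covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there are closed congruence arithmetic hyperbolic surfaces with asymptotically optimal diameter. The same holds for real, complex and quaternionic hyperbolic manifolds of every dimension, and for infinitely many symmetric spaces of higher rank.
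\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a symmetric space of non-compact type and let $h$ be its volume entropy, so that a ball of radius $r$ has volume $e^{(h+o(1))r}$. Comparing volumes shows that a closed manifold $M$ covered by $X$ satisfies $h\diam(M)\geq(1-o(1))\log\vol(M)$.

\begin{definition}
A sequence of closed manifolds $M_i$ covered by $X$ has \emph{asymptotically optimal diameter} if $\vol(M_i)\to\infty$ and
\[
\diam(M_i)=(1+o(1))\,h^{-1}\log\vol(M_i).
\]
For hyperbolic surfaces this reads $\diam(M_i)=(1+o(1))\log g(M_i)$, where $g$ is the genus.
\end{definition}

Budzinski--Curien--Petri \cite{BCP} produced such surfaces by gluing pairs of pants at random. Mathien--Petri \cite{MP} sharpened the error term, and Cai--Luo \cite{CL} found such surfaces among the covers of any closed hyperbolic surface. These constructions rest on splittings of the fundamental group, so they have no analogue for lattices with property (T). The paper \cite{BCP} ends by asking whether congruence covers of a closed arithmetic surface can have asymptotically optimal diameter. For congruence surfaces, the best bound known to us is $(2+o(1))\log g$, due to Steiner \cite{St}. The optimal bound is known for \emph{most} pairs of points \cite{SX,GK}, but exceptional pairs are a real obstacle: Sardari \cite{Sar} showed that they make the diameter of some principal congruence Ramanujan graphs too large by a factor of at least $4/3$.

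We show that the exceptional pairs can be removed without leaving the class of congruence manifolds. Here a manifold is called \emph{congruence} if its fundamental group is an arithmetic lattice containing a principal congruence subgroup.

\begin{theorem}\label{main}
Let $X$ be a real, complex or quaternionic hyperbolic space, or the symmetric space of one of the non-compact groups
\[
\mathrm{SL}_n(\R),\ \mathrm{SL}_n(\C),\ \mathrm{SL}_n(\mathbb H),\ \mathrm{SU}(a,b),\ \mathrm{Sp}_{2n}(\R),\ \mathrm{Sp}_{2n}(\C),\ \mathrm{Sp}(a,b).
\]
There is a sequence of closed congruence manifolds covered by $X$ with asymptotically optimal diameter.
\end{theorem}

For surfaces, the proof gives the following more precise statement.

\begin{theorem}\label{surfaces}
For every $\epsilon>0$ there is $d_0$ such that every closed congruence hyperbolic surface whose invariant trace field has degree at least $d_0$ has congruence covers $S'$ of arbitrarily large genus with
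\[
\diam(S')\leq(1+\epsilon)\log g(S').
\]
\end{theorem}

This answers the question of \cite{BCP} affirmatively if the base surface may change along the sequence. We do not know whether one base works for all $\epsilon$.

The arithmetic input is a lattice point estimate of the kind conjectured by Sarnak--Xue (Theorem \ref{count}). Such estimates are known for arithmetic lattices in $\mathrm{SL}_2(\R)$ and $\mathrm{SL}_2(\C)$ \cite{SX}, and for $\mathrm{SL}_n(\Z)$ \cite{AB}. We need one for cocompact lattices of all the types above, and we prove it from the geometric side of the trace formula.

\section{Constructing asymptotically minimal congruence covers}\label{construct}

This section deduces Theorems \ref{main} and \ref{surfaces} from the Random Congruence Cover Theorem, whose proof occupies Sections \ref{growth} and \ref{diameter}. The argument has two parts:
\begin{enumerate}[label=\arabic*.]
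\item by counting conjugacy classes, we show that almost all pairs of points in a principal congruence cover lie within the optimal distance;
\item we divide this cover by a few random deck transformations, which takes care of the remaining pairs. Over a field of large degree, these transformations generate a subgroup of negligible size.
\end{enumerate}
The second part is inspired by the method of Rogers \cite{Ro} for turning a near-covering of Euclidean space into a lattice covering.

\subsection{Admissible arithmetic groups}

\begin{definition}[Admissible group]\label{adm}
Let $F$ be a number field of degree $d\geq3$, and let $\G$ be a simply connected, absolutely almost simple $F$-group which is non-compact at exactly one archimedean place $v_0$. We call $\G$ \emph{admissible} if it has one of the following types:
\begin{itemize}
\item[(A)] $\G=\mathrm{SU}(B,*)$, where $B$ is a central simple algebra of degree $n\geq3$ over a quadratic extension $E/F$, with an involution of the second kind, and either $B$ is a division algebra or $E$ is a CM field;
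\item[(C)] $\G$ is a form of $\mathrm{Sp}_{2r}$ with $r\geq1$;
\item[(O)] $\G=\mathrm{Spin}(V)$, where $F$ is totally real and $V$ is a quadratic space of dimension $n\geq5$ and signature $(n-1,1)$ at $v_0$.
\end{itemize}
\end{definition}

\begin{proposition}\label{exist}
Every space in Theorem \ref{main} is the symmetric space of $\G(F_{v_0})$ for admissible groups $\G$ with $d$ arbitrarily large.
\end{proposition}

\begin{proof}
There are fields of arbitrarily large degree with no complex place, and also with exactly one. Type (O) is obtained from a diagonal form. By Borel--Harder \cite[Theorem B]{BH}, forms of a simply connected group prescribed at finitely many places are induced by a global form. Prescribe the required group at $v_0$ and the compact form at the other archimedean places. In type (A), also prescribe an anisotropic form at one finite place, which makes $B$ a division algebra. The hyperbolic spaces of dimensions $2$ and $3$ have type (C) with $r=1$.
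\end{proof}

From now on $\G$ is admissible, $D=\dim\G$, $G=\G(F_{v_0})$, and $X=G/K$ with base point $o$. Since $\G$ is compact at some place, it is $F$-anisotropic. Fix a compact open subgroup $K_f=\prod_{v\nmid\infty}K_v$ such that $\Gamma=\G(F)\cap K_f$ is torsion-free. Then $\Gamma\backslash X$ is a closed manifold. Implied constants may depend on $\Gamma$.

Fix a finite set $S_0$ of finite places, outside which $v$ is odd and unramified, $\G$ has a reductive model with unimodular Killing form, and $K_v=\G(\OO_v)$. Ideals $\n\subset\OO_F$ will always be prime to $S_0$. Let $K_v(\n)$ and $\Gamma(\n)$ be the kernels of reduction modulo $\n$, with $K_v(\n)=K_v$ for $v\nmid\n$. By strong approximation, $\Gamma/\Gamma(\n)=\G(\OO_F/\n)$.

The eigenvalues of $\gamma\in\Gamma(\n)$ in any representation of $\G$ are algebraic integers congruent to $1$ modulo $\n$. If $\n\neq\OO_F$, they therefore generate a torsion-free group.

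\subsection{A random model for congruence covers}

Call a prime number $p$ \emph{split} if it is prime to $S_0$ and splits completely in a fixed finite extension of $F$ over which $\G$ splits. There are infinitely many such primes. If $\G_0$ denotes the Chevalley group of the same type as $\G$, then for split $p$
\[
\overline\Gamma:=\Gamma/\Gamma(p^k)\cong\G_0(\Z/p^k)^d .
\]

\begin{definition}[Random congruence cover]
Fix $k\geq2$, and let $p$ be split. Choose $2k+1$ independent uniform elements $\xi_1,\dots,\xi_{2k+1}$ of $P=\Gamma(p)/\Gamma(p^k)$. Let $H$ be the subgroup they generate and $\Gamma_H$ its preimage in $\Gamma$. We put $\mathcal M_p=\Gamma_H\backslash X$.
\end{definition}

\begin{theorem}[Random Congruence Cover Theorem]\label{random}
Let $k\geq6D$ and $d\geq(2k+1)^k$. With probability tending to $1$ as $p\to\infty$ through split primes,
\[
\diam(\mathcal M_p)\leq\Big(1+\frac{7D}{k}\Big)\,h^{-1}\log\vol(\mathcal M_p).
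\]
\end{theorem}

\subsection{Proof of Theorems \ref{main} and \ref{surfaces}}

Let $X$ be as in Theorem \ref{main}. For each large $k$, Proposition \ref{exist} provides an admissible group with $d\geq(2k+1)^k$, and its dimension $D$ depends only on $X$. Since $\Gamma_H\subset\Gamma(p)$, the volume of $\mathcal M_p$ tends to infinity with $p$. Theorem \ref{random} therefore gives a closed congruence manifold $M_k$ of volume at least $k$ with $h\diam(M_k)\leq(1+7D/k)\log\vol(M_k)$. Together with the volume bound, this proves Theorem \ref{main}.

A closed congruence surface is covered by some $\Gamma\backslash X$, where $\G$ is the norm one group of a quaternion algebra over its invariant trace field. This group has type (C) with $D=3$. Theorem \ref{surfaces} follows by taking $k>\max(18,21/\epsilon)$ and $d_0=(2k+1)^k$. \qed

\section{Orbit growth of principal congruence subgroups}\label{growth}

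Let $\mathfrak a$ be a Cartan subspace of $G$, with its Riemannian norm, and let $\rho$ be the half sum of the positive restricted roots, counted with multiplicity. Then $h=2\|\rho\|$. Let $a_0\in\mathfrak a$ be the unit vector with $\rho(a_0)=h/2$, and put
\[
\Omega(T)=K\exp\big(\text{convex hull of the Weyl orbit of }Ta_0\big)K .
\]
The set $\Omega(T)$ is symmetric, its elements move $o$ by at most $T$, and every compact set lies in some $\Omega(T)$. The triangle inequality for the Cartan projection gives $\Omega(T)\Omega(T')\subset\Omega(T+T')$.

Let $\Xi$ be Harish-Chandra's spherical function. For dominant $a$ it satisfies $e^{-\rho(a)}\leq\Xi(e^a)\ll e^{-\rho(a)}(1+\|a\|)^{C}$. Also $\Xi(xgy)\asymp\Xi(g)$ for $x,y$ in a compact set. Integration in Cartan coordinates gives
\begin{equation}\label{ball}
\vol\Omega(T)=e^{(h+o(1))T},\qquad\int_{\Omega(T)}\Xi=e^{(h/2+o(1))T}.
\end{equation}

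Throughout this section $\n\neq\OO_F$, $N=\Nm\n$, and $T=2Dh^{-1}\log N$. Our aim is the following estimate.

\begin{theorem}\label{count}
For every $\epsilon>0$ we have
\[
\sum_{\gamma\in\Gamma(\n)\cap\Omega(T)}\Xi(\gamma)\ll_\epsilon N^\epsilon .
\]
\end{theorem}

\begin{remark}
In rank one, $\Omega(T)$ is a ball. Theorem \ref{count} then gives
\[
\#\{\gamma\in\Gamma(\n):\dist(o,\gamma o)\leq r\}\ll_\epsilon N^\epsilon e^{hr/2}\qquad(r\leq T).
\]
This is the bound conjectured by Sarnak--Xue \cite{SX}, in the range needed for their multiplicity estimates.
\end{remark}

By a \emph{class} we mean a geometric conjugacy class of $\G$. The identity is the only central element of $\Gamma$, so Theorem \ref{count} follows by combining the next two propositions.

\begin{proposition}\label{oneclass}
Uniformly for all classes $Y$ of dimension $2m>0$,
\[
\sum_{\gamma\in Y\cap\Gamma(\n)\cap\Omega(T)}\Xi(\gamma)\ll_\epsilon N^{-m+\epsilon}.
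\]
\end{proposition}

\begin{proposition}\label{classes}
At most $O(N^m)$ classes of dimension $2m>0$ meet $\Gamma(\n)\cap\Omega(T)$.
\end{proposition}

\subsection{Volumes of conjugacy classes}

Let $Y$ be the class of an element $\gamma\neq1$ of $\Gamma(\n)$, and write $\dim Y=2m$. As $\G$ is anisotropic and simply connected, $\gamma$ is semisimple, and its centralizer $I$ is connected, reductive and $F$-anisotropic. The values of the roots on $\gamma$ generate a torsion-free group. Hence $I$ becomes a Levi subgroup over $\overline F$.

Let $\theta$ be the Galois representation on the group of characters of $I$, tensored with $\C$. It is defined over $\mathbb Q$ and has no invariant vectors. Let $\mathfrak g$ and $\mathfrak i$ be the Lie algebras of $\G$ and $I$, and put
\[
\Delta=\det(1-\mathrm{Ad}\,\gamma\mid\mathfrak g/\mathfrak i)\in\OO_F\setminus\{0\}.
\]
For each place $v$, the Killing form on $\mathfrak g/\mathfrak i\cong\mathfrak i^\perp$ defines an invariant measure on $Y(F_v)$. Let $\mu_v$ be $|\Delta|_v^{1/2}$ times this measure, where absolute values are normalized. If $\omega$ is an invariant $F$-rational volume form on $Y$, then
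\begin{equation}\label{product}
\mu_v=|c|_v^{1/2}|\omega|_v\quad\text{for some }c\in F^\times\text{ independent of }v .
\end{equation}

\begin{lemma}[Uniform Volume Lemma]\label{uniform}
There is a constant $C$, independent of $\gamma$, $\n$ and the finite place $v$, such that
\[
\mu_v\big(Y(F_v)\cap K_v(\n)\big)\leq C\,|\n|_v^{m}.
\]
\end{lemma}

\begin{proof}
Suppose first that $v\notin S_0$. Choose a Galois extension $F'/F_v$ of bounded degree which splits a maximal torus containing $\gamma$. Extend $|\cdot|_v$ to $F'$, and let $\OO'$ be its ring of integers. Over $\OO'$ our model is the Chevalley group. The class $Y$ contains an element $t$ of the standard torus whose centralizer is a standard Levi subgroup $L$. Let $Q=LU$ be the corresponding parabolic subgroup, and let $U^-$ be opposite to $U$. Root coordinates identify both $U$ and $U^-$ with affine $m$-space.

\emph{Step 1: integral charts.} For each of the standard representatives $w$ of the Weyl group, define
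\[
\Phi_w:U^-\times U\to Y,\qquad\Phi_w(z,u)=(wz)\,tu\,(wz)^{-1}.
\]
The equation $yty^{-1}=tu$ defines an isomorphism of varieties $y\mapsto u$ from $U$ to itself, with Jacobian $\prod_\alpha(\alpha(t)^{-1}-1)$, where $\alpha$ runs over the roots of $U$. Hence $\Phi_w$ is an isomorphism onto the preimage of $wU^-Q/Q$ under $Y\cong\G/L\to\G/Q$. The invariant volume form on $\G/L$ is $dz\,dy$ in the coordinates $wzyL$. The numbers $\alpha(t)$ are units, so the Jacobian has absolute value $|\Delta|_v^{1/2}$. Thus $\mu_v=|dz\,du|_v$ on the $F_v$-points of this chart.

Let $x\in Y(F_v)\cap K_v(\n)$. Its image in the projective scheme $\G/Q$ is an $\OO'$-point. The sets $wU^-Q/Q$ cover $\G/Q$ over the residue field, so $x=\Phi_w(z,u)$ for some $w$ and some integral $z$. Then $tu=(wz)^{-1}x(wz)$ is integral and congruent to $1$ modulo $\n$, and hence so is $u$. Therefore $Y(F_v)\cap K_v(\n)$ is covered by the sets
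\[
Y_w=Y(F_v)\cap\Phi_w\big((\OO')^m\times(\n\OO')^m\big).
\]

\emph{Step 2: descent to $F_v$.} Fix an $\OO_v$-basis $(\beta_j)$ of $\OO'$. On $Y_w$, write the coordinates as $z_i=\sum_j\beta_jz_{ij}$ and $u_i=\sum_j\beta_ju_{ij}$, with $z_{ij}\in\OO_v$ and $u_{ij}\in\n\OO_v$. Expanding the exterior product bounds $|dz\,du|_v$ by a sum of boundedly many densities
\[
|dz_{1j_1}\wedge\dots\wedge dz_{mj_m}\wedge du_{1l_1}\wedge\dots\wedge du_{ml_m}|_v .
\]
Each is the pullback of Haar measure under an analytic map
\[
\Psi:Y_w\to\OO_v^m\times(\n\OO_v)^m .
\]

The coordinates of $\Psi$ are linear combinations of the Galois conjugates of the $z_i$ and $u_i$. So a non-critical point $x$ in a given fibre of $\Psi$ yields an isolated solution of the system consisting of the equations $x=\Phi_w^\varsigma(z^\varsigma,u^\varsigma)$, for $\varsigma\in\mathrm{Gal}(F'/F_v)$, and $2m$ linear equations in the unknowns $z^\varsigma,u^\varsigma$. This system has bounded size and bounded degree. By B\'ezout's theorem, each fibre has boundedly many non-critical points. The change of variables formula now gives $\mu_v(Y_w)\ll|\n|_v^m$.

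For each of the finitely many $v\in S_0$, there are only finitely many possible fields $F'$. Fix an isomorphism with the Chevalley group over each of them. The same argument applies, except that the coordinates of $u$ and the normalization of $\mu_v$ are controlled only up to constants depending on $v$.
\end{proof}

\begin{remark}
For fixed $v$, the boundedness of normalized orbital integrals is due to Harish-Chandra and Kottwitz; see \cite[Appendix A]{ST}. Uniform bounds for regular classes are closely related to \cite{Yun,CGH}. Bounding $p$-adic volumes by degrees goes back to Oesterl\'e \cite{Oe}.
\end{remark}

At most places we need a sharper formula. Let $q_v$ be the order of the residue field $k_v$, and let $L_v$ denote the local Artin factor.

\begin{lemma}\label{good}
If $v\notin S_0$ is finite and $v\nmid\Delta$, then $\theta$ is unramified at $v$ and
\[
\mu_v\big(Y(F_v)\cap K_v\big)=L_v(1,\theta)\big(1+O(q_v^{-2})\big).
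\]
\end{lemma}

\begin{proof}
For every root $\alpha$, the number $1-\alpha(\gamma)$ is zero or a unit. In this situation Kottwitz \cite[Proposition 7.1]{K86} shows that $I$ is unramified, that $I(F_v)\cap K_v$ is hyperspecial, and that $Y(F_v)\cap K_v$ is a single $K_v$-orbit. Its volume is therefore $q_v^{-2m}|\G(k_v)|/|I(k_v)|$. The claim follows from the formula for the order of a finite reductive group.
\end{proof}

At an archimedean place we use Harish-Chandra's Schwartz space. Its seminorms are the suprema of $|\phi'(g)|\,\Xi(g)^{-1}(1+\dist(o,go))^r$, where $r\geq0$ and $\phi'$ is obtained from $\phi$ by applying left and right invariant differential operators.

\begin{lemma}[Harish-Chandra]\label{arch}
For archimedean $v$, there is a continuous Schwartz seminorm $\|\cdot\|$, independent of $Y$, such that
\[
\Big|\int_{Y(F_v)}\phi\,d\mu_v\Big|\leq\|\phi\|\qquad\text{for all }\phi\in C_c^\infty(\G(F_v)).
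\]
\end{lemma}

\begin{proof}
We recall how this follows from two results of \cite[\S17 and \S37]{HC}. For a Cartan subgroup $J$, let $\mathcal I_\phi$ be Harish-Chandra's invariant integral. It is the orbital integral of $\phi$ on the regular part of $J$, multiplied by a square root of the Weyl discriminant. The first result says that every invariant derivative of $\mathcal I_\phi$ is bounded by a continuous seminorm of $\phi$. The second is the limit formula. It says that if $J$ is fundamental, then the derivative of $\mathcal I_\phi$ by the product of the positive coroots tends, at the identity, to a fixed nonzero multiple of $\phi(1)$.

Let $\delta\in Y(F_v)$ have centralizer $I_\delta$, and let $J$ be fundamental in $I_\delta(F_v)$. Near $\delta$, semisimple descent identifies $\mathcal I_\phi$ with the invariant integral of a test function on $I_\delta(F_v)$. The value of this function at the identity is, up to a factor of modulus one, the $\mu_v$-integral of $\phi$ over the orbit of $\delta$. By the limit formula in $I_\delta(F_v)$, this integral is a constant multiple of a limit of derivatives of $\mathcal I_\phi$. The constant and the derivative depend only on $(I_\delta,J)$. Such pairs form finitely many conjugacy classes, and $Y(F_v)$ consists of boundedly many orbits.
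\end{proof}

\subsection{Proof of Proposition \ref{oneclass}}

We may assume that $Y$ contains some $\gamma\in\Gamma(\n)\cap\Omega(T)$. Then $|\Nm\Delta|\ll N^{O(1)}$. Let $S$ consist of $S_0$ and the primes dividing $\Delta$. It contains the primes dividing $\n$, and $C^{\#S}\ll_\epsilon N^\epsilon$ for every constant $C$.

Fix a smooth bump function $\psi\geq0$ on $G$ and a large constant $C_0$. On the adelic group $\G(\A)$ define $\phi=\prod_v\phi_v$ by
\[
\phi_{v_0}=\psi*\big(\Xi\cdot1_{\Omega(T+C_0)}\big)*\psi,\qquad\phi_v=1_{K_v(\n)}\quad(v\nmid\infty),
\]
and $\phi_v=1$ at the compact archimedean places. Each Schwartz seminorm of $\phi_{v_0}$ is $\ll(\log N)^{O(1)}$.

Let $x$ range over the product of $K_f$ with a fixed neighbourhood of the identity at infinity. Since $K_v(\n)$ is normal in $K_v$, we have $\phi(x^{-1}\delta x)\gg\Xi(\delta)$ for all $\delta\in\Gamma(\n)\cap\Omega(T)$. Hence the sum to be estimated is at most a constant times
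\begin{equation}\label{unfold}
\int_{\G(F)\backslash\G(\A)}\sum_{\delta\in Y(F)}\phi(x^{-1}\delta x)\,dx=\sum_{[\delta]}\tau(I_\delta)\int_{I_\delta(\A)\backslash\G(\A)}\phi(x^{-1}\delta x)\,dx .
\end{equation}
Here $[\delta]$ runs over the $\G(F)$-orbits in $Y(F)$, all measures are Tamagawa measures, and $\tau$ is the Tamagawa number.

We now argue as in \cite{BR}. The $\G(\A)$-orbit of $\delta$ contains at most $|\ker^1(F,I_\delta)|$ rational orbits, where $\ker^1$ denotes the everywhere locally trivial classes in $H^1$. By the theorems of Sansuc and Kottwitz \cite{San,K88},
\[
\tau(I_\delta)\,|\ker^1(F,I_\delta)|=|\mathrm{Pic}(I_\delta)| .
\]
The right-hand side depends only on the root datum of $I_\delta$ with its Galois action, so it is bounded. Thus the numbers $\tau(I_\delta)$ belonging to one adelic orbit have bounded sum.

All the groups $I_\delta$ are inner forms of $I$, so they share the representation $\theta$. By \eqref{product} and the product formula, the quotient measures in \eqref{unfold} are, up to a bounded factor, the restrictions to the adelic orbits of the single measure
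\[
L(1,\theta)\prod_{v\mid\infty}\mu_v\prod_{v\nmid\infty}L_v(1,\theta)^{-1}\mu_v
\]
on $Y(\A)$. So \eqref{unfold} is at most a constant times the integral of $\phi$ against this measure. Apply Lemma \ref{arch} at infinity, Lemma \ref{uniform} at the places of $S$, and Lemma \ref{good} elsewhere. This gives the bound
\[
\ll L(1,\theta)\,(\log N)^{O(1)}\,C^{\#S}\,N^{-m}.
\]

Finally, $\theta$ factors through an extension of bounded degree which is unramified outside $S$, and hence has discriminant $\ll N^{O(1)}$. By Artin's induction theorem for rational characters, $L(1,\theta)$ is a product of boundedly many bounded rational powers of residues of Dedekind zeta functions of its subfields. The Brauer--Siegel theorem for fields of bounded degree gives $L(1,\theta)\ll_\epsilon N^\epsilon$. \qed

\subsection{Proof of Proposition \ref{classes}}

We may assume that $N$ is large. Let $b_1\geq b_2\geq\cdots$ be the eigenvalues of $Ta_0$ in the standard representation, which has dimension $n$ or $2r$. They are symmetric about $0$, since the opposition involution fixes $a_0$. Define $\sigma_j$ by
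\[
N^{\sigma_j}=|e^{b_1+\dots+b_j}|_{v_0},\qquad\sigma_0=0 .
\]
The sequence $(\sigma_j)$ is concave. Let $\gamma\in\Omega(T)$. The norm of $\gamma$ on the $j$-th exterior power is at most that of $e^{Ta_0}$. So any product of $j$ of its eigenvalues has absolute value at most $N^{\sigma_j}$ at $v_0$. At the other archimedean places its eigenvalues have modulus $1$.

Say that $x\in\OO_F$ has \emph{size} $\sigma$ if $|x|_{v_0}\ll N^\sigma$ and $|x|_v\ll1$ at the other archimedean places. We shall repeatedly use the following fact:
\begin{equation}\label{box}
\begin{gathered}
\text{if }\sigma\geq e,\text{ a residue class modulo }\n^e\\
\text{contains }O(N^{\sigma-e})\text{ integers of size }\sigma.
\end{gathered}
\end{equation}
Indeed, the region in question splits into $O(N^{\sigma-e})$ cells, in each of which all differences have norm less than $N^e$.

The set of eigenvalues of $\gamma$ determines its class up to boundedly many choices. For each type we sort these sets by an integer $s$, and compare their number with the dimension of the classes.

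\subsubsection*{Type (C)}
The relation $\rho(Ta_0)=D\log N$ reads $\sum_{j=1}^r\sigma_j=r(2r+1)$. Since $\sigma_1\leq\dots\leq\sigma_r$, we get $\sigma_r\geq2r+1$, and concavity gives $\sigma_j\geq2j$ for $j\leq r$.

Let $t_i^{\pm1}$ be the eigenvalues of $\gamma$, and put
\[
y_i=t_i+t_i^{-1}-2=(t_i-1)^2/t_i .
\]
Suppose the $y_i$ take $s$ distinct nonzero values. The $j$-th elementary symmetric function of these values lies in $\n^{2j}$ and has size $\sigma_j$. By \eqref{box}, the number of possibilities is $O(N^\kappa)$, where
\[
\kappa=\sum_{j=1}^s(\sigma_j-2j)\leq s(2r+1)-s(s+1)=r^2-(r-s)^2 .
\]
Let $m_1,\dots,m_s$ be the multiplicities of these values, and let $m_0$ be that of $0$. The centralizer is $\mathrm{Sp}_{2m_0}\times\prod_i\mathrm{GL}_{m_i}$. Since $\binom{m_i}2\leq(m_i-1)^2$ and $m_0+\sum_i(m_i-1)=r-s$,
\[
m=r^2-m_0^2-\sum_{i=1}^s\binom{m_i}2\geq r^2-(r-s)^2\geq\kappa .
\]

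\subsubsection*{Type (A)}
Now $\sum_{j=1}^{n-1}\sigma_j=n^2-1$ and $\sigma_j=\sigma_{n-j}$. Such a concave sequence is a convex combination of the sequences
\[
j\mapsto\frac{n^2-1}{l(n-l)}\min(j,l,n-j),\qquad1\leq l\leq n/2 .
\]
For $1\leq j\leq n/2$, each of these is at least $\min(3j,n+1)$. Hence $\sigma_j\geq2j+1$ in this range.

Let $f(x)=x^s+c_1x^{s-1}+\dots+c_s\in\OO_E[x]$ be the minimal polynomial of $\gamma$, so that $s\geq2$. Write a bar for the nontrivial automorphism of $E/F$. The roots of $\bar f$ are the inverses of those of $f$.

The product of the roots of $f$ is a root of unity. If $B$ is a division algebra, this is because the characteristic polynomial is a power of $f$. If $E$ is CM, it follows from Kronecker's theorem. The product is congruent to $1$ modulo $\n$, so it equals $1$. Therefore $c_{s-j}=(-1)^s\bar c_j$. Moreover $f\in\mathcal J^s$, where $\mathcal J$ is the ideal of $\OO_E[x]$ generated by $\n$ and $x-1$.

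Let $f$ and $f'$ be two such polynomials of degree $s$ which agree in $c_1,\dots,c_{j-1}$, where $j\leq s/2$. Put $\delta=c_j-c_j'$. Then $f-f'=x^j\varphi(x)$, where $\varphi$ has degree at most $s-2j$, its coefficient of $x^{s-2j}$ is $\delta$, and $\varphi(0)=(-1)^s\bar\delta$. As $x$ is invertible modulo $\mathcal J^s$, we have $\varphi\in\mathcal J^s$. This means that
\[
\varphi=\sum_{i\leq s-2j}a_i(x-1)^i\quad\text{with }a_i\in\n^{s-i}\OO_E .
\]
It follows that $\delta\in\n^{2j}\OO_E$. Evaluating at $0$ gives $\bar\delta\equiv\delta$ modulo $\n^{2j+1}$.

Fix a nonzero $\iota\in\OO_E$ with $\bar\iota=-\iota$. For $j<s/2$, the integers $c_j+\bar c_j$ and $\iota(c_j-\bar c_j)$ of $F$ have size $\sigma_j$. We have just seen that the earlier coefficients determine them modulo $\n^{2j}$ and $\n^{2j+1}$ respectively. For $j=s/2$, the coefficient $c_j$ lies in $F$ and is determined modulo $\n^s$. By \eqref{box} there are $O(N^\kappa)$ polynomials, where
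\[
\kappa=\sum_{i=1}^{s-1}\sigma_{\min(i,s-i)}-(2+3+\dots+s).
\]
The first sum consists of the $s-1$ smallest of the numbers $\sigma_1,\dots,\sigma_{n-1}$, whose mean is $n+1$. Let $m_1,\dots,m_s$ be the multiplicities of the eigenvalues. Then
\[
\kappa\leq\frac{(s-1)(2n-s)}2=\binom n2-\binom{n-s+1}2\leq\binom n2-\sum_i\binom{m_i}2=m .
\]

\subsubsection*{Type (O)}
Here only $b_1$ is positive, and $\sigma:=\sigma_1=n(n-1)/(n-2)>n$. Define $y_i$ as in type (C). Let $y_1,\dots,y_s$ be the nonzero ones, listed with multiplicity. Their elementary symmetric functions $e_j$ lie in $\n^{2j}$ and have size $\sigma$.

Every monic irreducible factor over $F$ of $\prod_{i\leq s}(x-y_i)$ has a nonzero constant term in $\n^2$. For large $N$, it must therefore have a root outside $[-4,0]$ at some archimedean place. There is at most one such root, and it occurs at $v_0$. So the polynomial is irreducible, and $y_1,\dots,y_s$ are distinct. The centralizer has Lie algebra $\mathfrak{so}_{n-2s}$ plus a centre of dimension $s$. Hence $m=s(n-s-1)$.

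The trace of $\gamma$ on the full spin module lies in $F$. Up to a power of $2$ it equals
\[
\chi=\prod_{i\leq s}\big(t_i^{1/2}+t_i^{-1/2}\big),
\]
where the square roots are those congruent to $1$. So $\chi\in\OO_F$ has size $\sigma/2$, and
\begin{equation}\label{spin}
\chi^2=\prod_{i\leq s}(4+y_i)=4^s+4^{s-1}e_1+\dots+e_s .
\end{equation}
Since $\chi\equiv2^s$ modulo $\n$, equation \eqref{spin} gives $\chi\equiv2^s$ modulo $\n^2$. It also shows that $\chi,e_1,\dots,e_{j-1}$ determine $e_j$ modulo $\n^{2j+2}$ if $j<s$, and determine $e_s$ exactly.

If $2s\leq n-1$, then $(s-\frac12)\sigma\leq sn$. So there are $O(N^\kappa)$ possibilities, where
\[
\kappa=\Big(\frac\sigma2-2\Big)+\sum_{j=1}^{s-1}(\sigma-2j-2)=\Big(s-\frac12\Big)\sigma-s(s+1)\leq m .
\]

If $2s=n$, we also use the difference of the half-spin traces,
\[
\chi'=\pm\prod_i\big(t_i^{1/2}-t_i^{-1/2}\big).
\]
It satisfies $\chi'^2=e_s$. After multiplication by a fixed integral square root of the signed discriminant of $V$, it lies in $\n^s$ and has size $\sigma/2>s$. Choose first $\chi'$, then $\chi$, and then $e_1,\dots,e_{s-2}$. Equation \eqref{spin} determines $e_{s-1}$. This time
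\[
\kappa=\Big(\frac\sigma2-s\Big)+\Big(\frac\sigma2-2\Big)+\sum_{j=1}^{s-2}(\sigma-2j-2)=(s-1)\sigma-s^2=s(s-1)=m .
\]
This proves Proposition \ref{classes}, and with it Theorem \ref{count}. \qed

\begin{remark}
Proposition \ref{classes} is the only step that uses the list of types in Definition \ref{adm}. We have not proved it for the remaining orthogonal groups or for the exceptional groups.
\end{remark}

\section{Diameter of random congruence covers}\label{diameter}

We now prove Theorem \ref{random}. The integer $k$ is fixed, $p$ is a large split prime, and $N=p^{dk}$ is the norm of $p^k\OO_F$. Recall that $\overline\Gamma=\Gamma/\Gamma(p^k)$, and note that $N^D\ll|\overline\Gamma|\leq N^D$.

\subsection{Almost all deck transformations are short}

The passage from Theorem \ref{count} to typical distances follows the strategy of \cite{SX,GK}. We include the details because the exponent below must not depend on the field $F$.

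The \emph{level} of an irreducible representation of $\overline\Gamma$ is the largest ideal $\n$ dividing $p^k$ such that the representation factors through $\Gamma/\Gamma(\n)$, ideals being ordered by inclusion.

\begin{lemma}\label{dimension}
An irreducible representation of level $\n$ has dimension at least $4^{-d}\Nm\n$.
\end{lemma}

\begin{proof}
The representation is a tensor product. So it suffices to consider a representation of $\G_0(\Z/p^j)$, with $j\geq1$, which is nontrivial on the kernel of reduction modulo $p^{j-1}$. For large $p$, this kernel is normally generated by a root element $x_\alpha(p^{j-1})$. Hence a faithful character of the root subgroup $\Z/p^j$ occurs in the representation. The torus acts on this subgroup by all squares of units. This produces at least $(p-1)p^{j-1}/2\geq p^j/4$ distinct characters.
\end{proof}

\begin{proposition}\label{almost}
Let $0<\eta\leq1$. There is a constant $C$ with the following property. Let $\mathcal E\subset\overline\Gamma$ be the set of elements having no lift $\gamma\in\Gamma$ with
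\[
\dist(o,\gamma o)\leq(1+\eta)Dh^{-1}\log N+C .
\]
Then $|\mathcal E|\leq N^{-\eta/3}|\overline\Gamma|$ for all large $p$.
\end{proposition}

\begin{proof}
Put $\epsilon=\eta/(7(D+1))$. Let $\nu$ be the density of the uniform probability measure on $\Omega(R)$. By \eqref{ball}, we can fix $R$ so large that
\[
\hat\nu:=\int\Xi\,\nu\leq e^{-(1-\epsilon)hR/2}.
\]
Since $\nu\ll\Xi$ and $\Xi*\nu=\hat\nu\,\Xi$, we have, uniformly in $j$,
\begin{equation}\label{power}
\nu^{*j}\ll\hat\nu^{\,j}\,\Xi\cdot1_{\Omega(jR)} .
\end{equation}
Convolution with $\nu$ defines a self-adjoint Hilbert--Schmidt operator $A$ on $L^2(\Gamma(p^k)\backslash X)$. It fixes constants and commutes with $\overline\Gamma$. Let $\HH_\n$ be the sum of the isotypic components of level $\n$, and let $\HH'=\bigoplus_{\n\neq\OO_F}\HH_\n$.

Fix $\n\neq\OO_F$ dividing $p^k$, and write $N_\n=\Nm\n$. For a large constant $C_1$, put $j_\n=\lfloor D(hR)^{-1}\log N_\n-C_1\rfloor$. The functions in $\HH_\n$ descend to $\Gamma(\n)\backslash X$, and $\Gamma(\n)$ is normal in $\Gamma$. Therefore
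\[
\tr(A^{2j_\n}|\HH_\n)\leq[\Gamma:\Gamma(\n)]\int_{\Gamma\backslash G}\sum_{\gamma\in\Gamma(\n)}\nu^{*2j_\n}(x^{-1}\gamma x)\,dx .
\]
We may restrict $x$ to a fixed compact set. If $C_1$ is large enough, only elements $\gamma\in\Omega(2Dh^{-1}\log N_\n)$ contribute. So \eqref{power} and Theorem \ref{count} give
\begin{equation}\label{trace}
\tr(A^{2j_\n}|\HH_\n)\ll N_\n^{D}\,N_\n^{-(1-\epsilon)D}\,N_\n^\epsilon=N_\n^{\eta/7}.
\end{equation}

By Lemma \ref{dimension}, every eigenvalue $\lambda$ of $A$ on $\HH_\n$ has multiplicity $\gg N_\n$. For large $p$, estimate \eqref{trace} therefore gives $\lambda^{2j_\n}\leq N_\n^{-1/2}$, and so $\lambda^2\leq e^{-hR/(2D)}$.

Now let $j=\lceil(1+\eta)D(hR)^{-1}\log N\rceil$. Then $j-j_\n\geq\eta D(hR)^{-1}\log N$, so $\lambda^{2(j-j_\n)}\leq N^{-\eta/2}$. There are fewer than $(k+1)^d$ levels. Summing over them, we obtain for large $p$
\begin{equation}\label{small}
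\tr(A^{2j}|\HH')\leq N^{-\eta/3}.
\end{equation}

Let $\mathcal F\ni o$ be a bounded fundamental domain for $\Gamma$, viewed as a tile of $\Gamma(p^k)\backslash X$. Its indicator function decomposes as $u=|\overline\Gamma|^{-1}+u'$ with $u'\in\HH'$. The $\overline\Gamma$-translates of $u$ are orthogonal and have squared norm $\vol\mathcal F$. Hence
\[
|\overline\Gamma|\cdot\|A^ju'\|^2\leq\vol\mathcal F\cdot\tr(A^{2j}|\HH').
\]
The function $A^ju$ is supported within distance $jR$ of $\mathcal F$. If $C=R+2\diam\mathcal F$, it therefore vanishes on every tile indexed by $\mathcal E$. On these tiles $A^ju'=-|\overline\Gamma|^{-1}$, so
\[
\|A^ju'\|^2\geq|\mathcal E|\,|\overline\Gamma|^{-2}\vol\mathcal F .
\]
Comparing the last two inequalities with \eqref{small} proves the proposition.
\end{proof}

\subsection{Small subgroups}

The following bound does not involve $d$. This is why fields of large degree are useful.

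\begin{lemma}\label{subgroup}
Any $2k+1$ elements of $P=\Gamma(p)/\Gamma(p^k)$ generate a subgroup of order at most $p^{(2k+1)^k}$.
\end{lemma}

\begin{proof}
We have $[\Gamma(p^i),\Gamma(p^j)]\subset\Gamma(p^{i+j})$, and $p$-th powers of elements of $\Gamma(p^i)$ lie in $\Gamma(p^{i+1})$. So $P$ is nilpotent of class less than $k$, and its exponent divides $p^{k-1}$. For a subgroup $H$ with $2k+1$ generators, the $i$-th factor of the lower central series is abelian and has at most $(2k+1)^i$ generators. Hence
\[
\log_p|H|\leq(k-1)\sum_{i=1}^{k-1}(2k+1)^i\leq(2k+1)^k.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{random}}

Apply Proposition \ref{almost} with $\eta=6D/k$. Then $\mathcal E$ has density at most $N^{-2D/k}$ in $\overline\Gamma$. The index of $P$ is at most $p^{dD}=N^{D/k}$. So for any $x,y\in\overline\Gamma$ and a uniform element $\xi\in P$,
\[
\mathbb P(x\xi y\in\mathcal E)\leq N^{-D/k}.
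\]
The elements $\xi_1,\dots,\xi_{2k+1}$ are independent, and there are at most $N^{2D}$ pairs $(x,y)$. Hence, with probability at least
\[
1-N^{2D}N^{-(2k+1)D/k}=1-N^{-D/k},
\]
every pair $(x,y)$ has an index $i$ with $x\xi_iy\notin\mathcal E$. Assume that this happens.

Let $\gamma_1,\gamma_2\in\Gamma$ have images $x,y$ in $\overline\Gamma$. Choose $i$ as above, and let $\gamma$ be a short lift of $x\xi_iy$. Then $\delta=\gamma_1^{-1}\gamma\gamma_2^{-1}$ reduces to $\xi_i$, so it lies in $\Gamma_H$. Moreover
\[
\dist(\gamma_1^{-1}o,\,\delta\gamma_2o)=\dist(o,\gamma o)\leq(1+\eta)Dh^{-1}\log N+C .
\]
Every point of $X$ lies within bounded distance of $\Gamma o$. It follows that
\[
h\diam(\mathcal M_p)\leq\Big(1+\frac{6D}k\Big)D\log N+O(1).
\]

On the other hand, Lemma \ref{subgroup} and the hypothesis $d\geq(2k+1)^k$ give $|H|\leq p^d=N^{1/k}$. Therefore
\[
\log\vol(\mathcal M_p)=\log\frac{|\overline\Gamma|}{|H|}+O(1)\geq\Big(1-\frac1{kD}\Big)D\log N-O(1).
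\]
Since $k\geq6D$ and $D\geq3$,
\[
\Big(1+\frac{6D}k\Big)\Big(1-\frac1{kD}\Big)^{-1}\leq\Big(1+\frac{6D}k\Big)\Big(1+\frac1k\Big)<1+\frac{7D}k .
\]
The bounded terms are negligible as $p\to\infty$, and the theorem follows. \qed

\end{document}
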